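\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Perf}{{\rm Perf}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Alb}{{\rm Alb}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\sat}{{\rm sat}}
\newcommand{\tw}{{\rm tw}}
\newcommand{\geo}{{\rm geo}}

\begin{document}
\title[The Grothendieck ring of dg categories]{Varieties do not generate the Grothendieck ring of dg categories}
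\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $k$ be an algebraically closed field, and let $K_0(\sat_k)$ be the Grothendieck ring of saturated dg categories over $k$. It has one generator $[\sA]$ for each smooth, proper, idempotent complete pretriangulated dg category $\sA$, and one relation $[\sA]=[\sA_1]+[\sA_2]$ for each semiorthogonal decomposition $\sA=\langle \sA_1,\sA_2\rangle$. This ring goes back to Bondal, Larsen and Lunts \cite{BLL}, and coincides with To\"en's secondary Grothendieck ring (\cite{To}, \cite{Ta2}). It contains three subgroups
$$
\Gamma\subset \Gamma^{\tw}\subset \Gamma^{\geo}.
$$
The first is generated by the categories $\Perf(X)$ with $X$ smooth and projective. The second is generated by their twists $\Perf(X,\alpha)$ by Brauer classes. The third is generated by the geometric categories of Orlov \cite{Or}, that is, by the admissible subcategories of the $\Perf(X)$.

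In characteristic $0$, the group $\Gamma$ is the image of the categorical measure
$$
K_0({\rm Var}_k)\to K_0(\sat_k)
$$
of \cite{BLL}. Whether this measure is surjective is the noncommutative analogue of a question which Grothendieck raised for the Grothendieck ring of motives \cite{GS}. To our knowledge it has remained open over every algebraically closed field, in particular over $\C$. We show that the answer is negative, already for geometric categories, and that in characteristic $0$ both inclusions above have infinite index.

For a saturated category $\sA$ with Serre functor $S_{\sA}$ and Hochschild homology $HH_*(\sA)$, set
$$
\delta_i(\sA)=\det\big(S_{\sA}\,|\,HH_i(\sA)\big)^2\in k^\times .
$$
Let $\mu_\infty\subset k^\times$ be the group of roots of unity.

\begin{thm}\label{A}
The $\delta_i$ define a homomorphism
$$
\delta=(\delta_i)_{i\geq 2}: K_0(\sat_k)\to \bigoplus_{i\geq 2}k^\times .
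$$
It is trivial on $\Gamma^{\tw}$, and $\delta(\Gamma^{\geo})$ contains $\bigoplus_{i\geq2}\mu_\infty$. In particular $\Gamma^{\geo}/\Gamma^{\tw}$ maps onto $\bigoplus_{i\geq2}\mu_\infty$. Moreover, there are geometric categories $\sA$ with $[\sA]\neq[\sA^{\rm op}]$.
\end{thm}

Thus the cokernel of the categorical measure is not finitely generated, and no positive integer kills it. Twisted varieties are invisible to $\delta$. They are separated from varieties by another invariant, which depends only on the noncommutative Chow motive with integer coefficients (see section 1).

\begin{thm}\label{B}
Let $J$ be the Jacobian of a curve of genus $2$ over $k$, with $\End(J)=\Z$. Let $\ell$ be an odd prime invertible in $k$, let $\chi_1,\chi_2\in H^1(J,\Z/\ell)$ be linearly independent and orthogonal for the Weil pairing, and let $\alpha$ be the Brauer class of the cyclic algebra $(\chi_1,\chi_2)$. Then, in the Grothendieck group of noncommutative Chow motives, the class of $\Perf(J,\alpha)$ is not an integral combination of classes of smooth projective varieties. In particular $[\Perf(J,\alpha)]\notin\Gamma$. Moreover $\Gamma^{\tw}/\Gamma$ maps onto $\bigoplus_\ell\Z/2$, the sum being taken over all such primes.
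\end{thm}

\noindent
In characteristic $0$ one may take the curve $y^2=x^5-x-1$ (\cite{Za}).

Over a field which is not algebraically closed, examples can come from the field itself. In characteristic $0$ the Brauer group injects into $K_0(\sat_k)$ by Tabuada \cite{Ta2}, and $\Gamma$ is fixed by $\sA\mapsto\sA^{\rm op}$. So a central simple algebra of period $>2$ does not lie in $\Gamma$. For algebraically closed fields, the closest earlier work is that of Bergh, Gorchinskiy, Larsen and Lunts \cite{BGLL}. They prove that the class of a quotient stack is, in many cases, the categorical measure of the extended quotient. They also use Heisenberg groups and torsion in topological $K$-theory to show that this formula fails in general, in the Grothendieck ring of geometric categories. Their result distinguishes two classes, but does not place either of them outside $\Gamma$. On our examples, both invariants take values of finite order. We do not know whether $K_0(\sat_k)/\Gamma$ is a torsion group, and we prove nothing about Grothendieck's original question, which concerns motives with rational coefficients.

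Both obstructions are determinants. The action of the Serre functor on Hochschild homology generalizes the Coxeter transformation, and is studied as a derived invariant in \cite{Ar}. Its eigenvalues change when categories are glued, but its determinant is multiplicative. We compute it for a Heisenberg twist of a family of orbifold curves, where it localizes at the orbifold points (section 2). The second obstruction is the rank modulo $\ell$ of a pairing given by a determinant of cohomology. For a variety this pairing is alternating, because the tensor product is commutative. The rank should be thought of as the multiplicity of an abelian variety in an intermediate Jacobian (compare \cite{MT}). Multiplicities of this kind were used for $K_0({\rm Var}_k)$ by Poonen \cite{Poo} and Ekedahl \cite{Ek}. The abelian variety we use (section 3) is symplectic in the sense of Polishchuk \cite{Pol}.

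\section{Two determinants}

\subsection{Saturated categories and motives}\label{prelim}

From now on a variety is smooth, projective and connected, and a functor between saturated categories is given by a bimodule. We use the following standard facts (\cite{BK}, \cite{Sh}, \cite{Ta1}, \cite{Ta2}). Functors between saturated categories have left and right adjoints. A saturated category has a Serre functor, and its semiorthogonal components are saturated. The graded vector space $HH_*(\sA)$ is finite dimensional and satisfies the K\"unneth formula. The map induced on $HH_*$ by a functor $\sA\to\sB$ depends only on its class in $K_0(\sA^{\rm op}\otimes\sB)$, and is additive in this class. In particular the shift acts by $-1$.

On a variety $X$, a class of rank $0$ in $K_0(X)$ is nilpotent, since multiplication by it lowers the filtration by dimension of support. Therefore, if $\Perf(X)$ acts on $\sA$ by tensor products, the line bundles on $X$ act unipotently on $HH_*(\sA)$.

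The category of noncommutative Chow motives is the idempotent completion of the additive category with objects $U(\sA)$, for $\sA$ saturated, and with
$$
\Hom(U(\sA),U(\sB))=K_0(\sA^{\rm op}\otimes\sB).
$$
Semiorthogonal decompositions become direct sums \cite{Ta1}, so $U$ defines a homomorphism from $K_0(\sat_k)$ to the Grothendieck group of this additive category. We write $U(X)$ and $U(X,\alpha)$ for the motives of $\Perf(X)$ and $\Perf(X,\alpha)$. We shall also use that the quotient of $K_0(\sA)$ by the kernel of the Euler form is finitely generated, for every saturated $\sA$. This is \cite{TV}, Theorem 1.2, in characteristic $0$, and \cite{Ta3}, Theorem 6.1 of the arXiv version, in positive characteristic.

\subsection{The determinant of the Serre functor}

\begin{lem}\label{serre}
Each $\delta_i$ defines a homomorphism $K_0(\sat_k)\to k^\times$, which is trivial on $\Gamma^{\tw}$.
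\end{lem}

\begin{proof}
Let $\sA=\langle\sA_1,\sA_2\rangle$, with $\Hom(\sA_2,\sA_1)=0$, and let $\iota_1,\iota_2$ be the inclusions. Let $p_1$ be the left adjoint of $\iota_1$, and $p_2$ the right adjoint of $\iota_2$. The triangle $\iota_2p_2\to{\rm id}\to\iota_1p_1$ gives
$$
HH_i(\sA)=HH_i(\sA_1)\oplus HH_i(\sA_2),
$$
with inclusions $\iota_1,\iota_2$ and projections $p_1,p_2$. By adjunction (\cite{BK}),
$$
S_{\sA_2}\cong p_2S_{\sA}\iota_2,\qquad S_{\sA_1}^{-1}\cong p_1S_{\sA}^{-1}\iota_1 .
$$
Hence, if $s$ is the block matrix of $S_{\sA}$ on $HH_i(\sA)$, then $S_{\sA_2}$ acts by the block $s_{22}$, and $S_{\sA_1}^{-1}$ acts by the block $(s^{-1})_{11}$. Jacobi's identity for complementary minors,
$$
\det (s_{22})=\det(s)\cdot\det\big((s^{-1})_{11}\big),
$$
gives $\delta_i(\sA)=\delta_i(\sA_1)\delta_i(\sA_2)$.

The Serre functor of $\Perf(X,\alpha)$ is $-\otimes\omega_X[\dim X]$. It acts on $HH_i$ by a unipotent operator times a sign, so its determinant is $\pm1$.
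\end{proof}

\subsection{The determinant of cohomology}

Let $T$ be a variety, and let $\sigma$ be the exchange of the factors of $T\times T$. For a variety $X$ with a Brauer class $\alpha$ one has
\begin{align*}
\Hom(U(T),U(X,\alpha))&=K_0(T\times X,\alpha),\\
\Hom(U(X,\alpha),U(T))&=K_0(T\times X,\alpha^{-1}).
\end{align*}
The composite of elements $x$ and $y$ of these two groups is
$$
x*y=Rp_{12*}(p_{13}^*x\otimes p_{23}^*y)\in K_0(T\times T),
$$
where the $p_{ij}$ are the projections of $T\times T\times X$.

Let $\sE$ be an $\alpha$-twisted vector bundle of rank $f>0$. Then $[\sE\otimes\sE^\vee]$ has an inverse $w$ in $K_0(X)[1/f]$. The maps
$$
x\mapsto x'=x\otimes\sE^\vee,\qquad y\mapsto y'=y\otimes\sE\otimes w
$$
identify both groups, after inverting $f$, with $K_0(T\times X)[1/f]$, and
\begin{equation}\label{untwist}
x*y=x'*y'\quad\text{in }K_0(T\times T)[1/f].
\end{equation}

Now let $\ell$ be an odd prime, and let
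$$
\varepsilon:\Pic(T\times T)\to\F_\ell
$$
be a homomorphism which kills the numerically trivial line bundles and satisfies $\varepsilon\circ\sigma^*=-\varepsilon$. For a noncommutative Chow motive $M$, we denote by $r(M)$ the rank over $\F_\ell$ of the pairing
\begin{align*}
\Hom(U(T),M)/\ell\ \times\ \Hom(M,U(T))/\ell&\to\F_\ell,\\
(x,y)&\mapsto\varepsilon(\det(y\circ x)).
\end{align*}

\begin{prop}\label{parity}
The rank $r(M)$ is finite, and is additive on direct sums. If $X$ is a variety and $\alpha$ is the class of an Azumaya algebra of rank prime to $\ell$, then $r(U(X,\alpha))$ is even. In particular $r(U(X))$ is even.
\end{prop}

\begin{proof}
The pairing for $M\oplus M'$ is the orthogonal sum of those for $M$ and $M'$. This proves additivity, and reduces finiteness to the case $M=U(\sA)$. Composition with a functor $\sA\to\Perf(T)$ is a functor between saturated categories of bimodules. It has adjoints, so it preserves the kernels of the Euler forms. If $z\in K_0(T\times T)$ lies in the kernel of the Euler form, then testing against points and curves shows that $z$ has rank $0$ and that $\det z$ is numerically trivial. Thus the pairing depends only on the image of $x$ in a finitely generated group, and $r(M)$ is finite.

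By \eqref{untwist} we may assume for the last assertions that $\alpha$ is trivial. Then $x$ and $y$ run through the same group, and $y*x=\sigma^*(x*y)$. So the pairing is skew-symmetric. As $\ell$ is odd, its rank is even.
\end{proof}

\section{Proof of the first theorem}

\subsection{Notations}

Let $c$ be a prime and $n=cm+1$ with $m\geq1$, where $c$ and $n$ are invertible in $k$. Let $\zeta\in k$ be a primitive $n$-th root of unity. We denote by $C$ the smooth projective curve with affine equation
$$
x^c=y^n+1,
$$
by $g$ its automorphism with $g^*x=x$ and $g^*y=\zeta y$, and by $G$ the group generated by $g$.

The group $G$ acts freely outside a set $\Sigma$ of $c+1$ fixed points. These are the $c$ points with $y=0$, at which $y$ is a local parameter, and the point at infinity, at which $y^m/x$ is a local parameter. Let $\chi$ be the character of $G$ on the cotangent space at a point with $y=0$. The character on the cotangent space at $P\in\Sigma$ is then $\chi^{w_P}$, where $w_P=1$ if $y(P)=0$ and $w_\infty=m$. All the $w_P$ are prime to $n$. We set
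$$
b=\sum_{P\in\Sigma}w_P=c+m .
$$
The stack $\sC=[C/G]$ is a weighted projective line, so $\Perf(\sC)$ has a full exceptional collection \cite{GL}. Hence its Hochschild homology is concentrated in degree $0$, and the Chern character identifies it with
$$
V=K_0(\sC)\otimes k,
$$
compatibly with functors. For $\lambda^n=1$, let $V_\lambda\subset V$ be the eigenspace of $-\otimes\chi$ with eigenvalue $\lambda$.

Let $Y$ be a variety with an automorphism $h$ which generates a free action of $\Z/n$. The Heisenberg group
$$
H=\langle g,h,z\mid g^n=h^n=z^n=1,\ z\text{ central},\ hgh^{-1}=zg\rangle
$$
acts on $C\times Y$: the element $g$ acts on $C$, the element $h$ acts on $Y$, and $z$ acts trivially. For a faithful character $\psi$ of $\langle z\rangle$, we denote by $\sA_\psi$ the category of $H$-equivariant perfect complexes on $C\times Y$ on which $z$ acts through $\psi$. It is a direct factor of $\Perf([C\times Y/H])$. By \cite{BLS}, the category of perfect complexes on a tame smooth projective stack over any field is geometric. So $\sA_\psi$ is geometric. Duality gives $\sA_\psi^{\rm op}\cong\sA_{\psi^{-1}}$.

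Let $\sB_\psi$ be the analogous category for the normal subgroup $H_0=G\times\langle z\rangle$. Forgetting $z$ gives
$$
\sB_\psi\cong\Perf(\sC\times Y),\qquad HH_i(\sB_\psi)=V\otimes HH_i(Y).
$$
Conjugation by $h$ defines an autoequivalence $\tau$ of $\sB_\psi$. Because of the relation $hgh^{-1}=zg$, it is the pullback $h^*$ on $Y$, followed by the twist by the character $g\mapsto\psi(z)^{\pm1}$ of $G$. The sign depends only on conventions. We fix $\psi$ so that this character is $\chi$, and write $\sA=\sA_\psi$ and $\sB=\sB_\psi$.

\subsection{Proof}

\begin{lem}\label{curve}
For every $\lambda$, the determinant of $-\otimes\omega_{\sC}$ on $V_\lambda$ is $\lambda^b$.
\end{lem}

\begin{proof}
The complement of $\Sigma$ in $\sC$ is an open subscheme of the affine line, and has $K_0=\Z$. By the localization sequence, the kernel $V^0$ of the rank $V\to k$ is spanned by the classes
$$
e_{P,\lambda}=\sum_{j=0}^{n-1}\lambda^{-j}[\sO_P\otimes\chi^j],\qquad P\in\Sigma,\ \lambda^n=1.
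$$
They satisfy
$$
\chi\otimes e_{P,\lambda}=\lambda\, e_{P,\lambda},\qquad
\omega_{\sC}\otimes e_{P,\lambda}=\lambda^{w_P}e_{P,\lambda},
$$
and both $\chi$ and $\omega_{\sC}$ act trivially on $V/V^0$. So $\omega_{\sC}$ is unipotent on $V_1$. For $\lambda\neq1$, the space $V_\lambda$ is spanned by the $e_{P,\lambda}$ with $P\in\Sigma$. The derived restriction of $e_{P,\lambda}$ to $P'\in\Sigma$ vanishes for $P'\neq P$. For $P'=P$ it is
$$
(1-\lambda^{w_P})\sum_j\lambda^{-j}\chi^j ,
$$
which is nonzero in the representation ring of $G$ tensored with $k$, since $w_P$ is prime to $n$. Thus the $e_{P,\lambda}$ form a basis of $V_\lambda$, and the determinant is $\prod_P\lambda^{w_P}$.
\end{proof}

\begin{prop}\label{formula}
For all $i$ one has
$$
\delta_i(\sA)=\det\big(h^*\,|\,HH_i(Y)\big)^{-2b},\qquad
\delta_i(\sA^{\rm op})=\delta_i(\sA)^{-1}.
$$
\end{prop}

\begin{proof}
Let $\Res:\sA\to\sB$ and $\Ind:\sB\to\sA$ be the inverse and direct image under the finite \'etale map $[C\times Y/H_0]\to[C\times Y/H]$. Base change and the projection formula give
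$$
\Res\circ\Ind\cong\bigoplus_{j=0}^{n-1}\tau^j,\qquad
\Ind\circ\Res\cong-\otimes k[H/H_0].
$$
As $h$ acts freely on $Y$, the equivariant bundle $\sO\otimes k[H/H_0]$ is a sum of $n$ line bundles pulled back from the variety $Y/\langle h\rangle$. By \ref{prelim}, the functor $\Ind\circ\Res$ acts on $HH_i(\sA)$ as $n$ plus a nilpotent operator, hence invertibly. So on $HH_i$ the map $\Res$ is injective and the map $\Ind$ is surjective. The image of $\Res$ is therefore that of $\sum_j\tau^j$, which is the space of invariants of $\tau$. Writing $W_\lambda$ for the eigenspace of $h^*$ on $HH_i(Y)$ with eigenvalue $\lambda$, we obtain
$$
\Res: HH_i(\sA)\xrightarrow{\ \sim\ }\bigoplus_{\lambda^n=1}V_{\lambda^{-1}}\otimes W_\lambda .
$$

The Serre functors of $\sA$ and $\sB$ are both $-\otimes\omega_{C\times Y}[\dim Y+1]$, so they commute with $\Res$. On each summand the Serre functor acts, up to sign, by the tensor product of the operators $\omega_{\sC}$ and $\omega_Y$. The second one commutes with $h^*$ and is unipotent. Lemma \ref{curve} now gives
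$$
\det\big(S_{\sA}\,|\,HH_i(\sA)\big)=\pm\prod_\lambda\lambda^{-b\dim W_\lambda}
=\pm\det\big(h^*\,|\,HH_i(Y)\big)^{-b}.
$$
For $\sA^{\rm op}\cong\sA_{\psi^{-1}}$, the character $\chi$ in $\tau$ is replaced by $\chi^{-1}$. The invariants become $\bigoplus V_\lambda\otimes W_\lambda$, and the exponent changes sign.
\end{proof}

We now choose $Y$. Let $d\geq2$, let $A$ be an abelian variety of dimension $d-1$, and set $Y=C\times A$. Let $h$ be the product of $g$ with the translation by a point of exact order $n$. It generates a free action. The spectral sequence $H^q(Y,\Omega_Y^p)\Rightarrow HH_{p-q}(Y)$ shows that $HH_i(Y)=0$ for $i>d$, and that
$$
HH_d(Y)=H^0(Y,\omega_Y)\cong H^0(C,\omega_C),
$$
with $h^*$ acting as $g^*$.

The curve $C$ has genus $(c-1)(n-1)/2$. The form $dy/x^{c-1}$ has no zero or pole in the affine part, and $x$ and $y$ have poles of orders $n$ and $c$ at infinity. It follows that the forms
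$$
y^{u-1}x^{-v}dy,\qquad 1\leq v\leq c-1,\quad 1\leq u\leq mv,
$$
are a basis of $H^0(C,\omega_C)$. So the determinant of $g^*$ is $\zeta^N$, where
$$
N=\sum_{v=1}^{c-1}\frac{mv(mv+1)}2=\frac{m^2c(c-1)(2c-1)}{12}+\frac{mc(c-1)}4 .
$$
Since $cm\equiv-1$ modulo $n$, one has
$$
12cN\equiv-(c^2-1),\qquad cb\equiv c^2-1\pmod n .
$$
By Proposition \ref{formula}, $\delta_d(\sA)=\zeta^{-2bN}$. Hence
\begin{equation}\label{value}
\delta_d(\sA)^{6c^2}=\zeta^{(c^2-1)^2},\qquad \delta_i(\sA)=1\ \text{ for }i>d,
\end{equation}
and all the $\delta_i(\sA)$ are roots of unity. For instance, $c=2$ and $n=5$ give $b=4$, $N=3$ and $\delta_d(\sA)=\zeta$.

Let $M>2$ be an integer invertible in $k$. Choose a prime $c$ which is invertible in $k$ and does not divide $M$. Let $M'$ be the largest divisor of $(c^2-1)^2$ invertible in $k$, and take $n=(MM')^{c-1}$. Then $n\equiv1$ modulo $c$, and $\zeta^{(c^2-1)^2}$ has order $n/M'$, a multiple of $M$. By \eqref{value} the order of $\delta_d(\sA)$ is divisible by $M$. In particular $\delta_d(\sA)\neq\delta_d(\sA^{\rm op})$, so $[\sA]\neq[\sA^{\rm op}]$.

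Taking multiples of the classes $[\sA]$, we find for each $d\geq2$ and each $\xi\in\mu_\infty$ an element of $\Gamma^{\geo}$ with $\delta_d=\xi$, with $\delta_i=1$ for $i>d$, and with $\delta_i\in\mu_\infty$ for $i<d$. By induction on $d$, the group $\delta(\Gamma^{\geo})$ contains $\bigoplus_{2\leq i\leq d}\mu_\infty$ for all $d$. By Lemma \ref{serre}, $\delta$ is a homomorphism which is trivial on $\Gamma^{\tw}$. Finally $\mu_\infty$ is divisible, hence a direct summand of $k^\times$. Composing $\delta$ with a retraction onto $\mu_\infty$ in each degree gives the surjection of Theorem \ref{A}. \qed

\section{Proof of the second theorem}

\subsection{Notations}

In this section $C$ is the curve of genus $2$ with Jacobian $J$. We write $P\mapsto\bar P$ for its hyperelliptic involution, and $j:C\to J$ for an Abel--Jacobi map. We fix an isomorphism $\Z_\ell(1)\cong\Z_\ell$. Let
$$
L=H_1(J,\Z_\ell)=H_1(C,\Z_\ell),
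$$
with its unimodular alternating Weil pairing $e$. We choose $e_1,e_2\in L$ with $e(e_1,e_2)=0$, such that $\chi_i=e(e_i,-)$ modulo $\ell$. Define $a\in\End(L)$ by
$$
a(u)=e(e_1,u)\,e_2-e(e_2,u)\,e_1 .
$$
Then $a^2=0$, the reduction of $a$ modulo $\ell$ is nonzero, and $e(au,u')=e(u,au')$. Moreover
\begin{equation}\label{cup}
e(au,u')\equiv\chi_1(u)\chi_2(u')-\chi_2(u)\chi_1(u')\pmod\ell .
\end{equation}
Sheaves twisted by $\alpha$ are taken on the $\mu_\ell$-gerbe with class $\chi_1\cup\chi_2\in H^2(J,\mu_\ell)$.

We set
$$
\Lambda=\{(u,v)\in L\oplus L\mid v\equiv au \bmod \ell\},
$$
and, for $\xi=(u,v)$ and $\xi'=(u',v')$,
$$
\eta(\xi,\xi')=\frac1\ell\big(e(v,u')-e(u,v')\big).
$$
In the coordinates $(u,w)$ on $\Lambda$ given by $v=au+\ell w$, this form is $e(w,u')-e(u,w')$. So $\eta$ is a unimodular symmetric form on $\Lambda$. The algebra $M_2(\Q_\ell)$ acts on $(L\oplus L)\otimes\Q_\ell$, and the adjoint of $\varphi\in M_2(\Q_\ell)$ with respect to $\eta$ is $\varphi^*={\rm tr}(\varphi)-\varphi$. We denote by $R\subset M_2(\Q_\ell)$ the subring of the $\varphi$ with $\varphi(\Lambda)\subset\Lambda$.

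Finally, let
$$
(p,q):T\to C\times J
$$
be the connected \'etale Galois cover defined by the surjection
$$
\pi_1(C\times J)\to L\oplus L\to L/\ell L,\qquad (u,v)\mapsto v-au .
$$
As $\pi_1(J)$ already maps onto $L/\ell L$, the smooth map $p$ has connected fibres.

\subsection{Proof}

\begin{lem}\label{order}
Every $\varphi=(\varphi_{ij})\in R$ has entries in $\Z_\ell$, and satisfies $\varphi_{21}\equiv0$ and $\varphi_{11}\equiv\varphi_{22}$ modulo $\ell$. Hence $\rho(\varphi)=\varphi_{11}\bmod\ell$ is a ring homomorphism $R\to\F_\ell$, and $\rho(\varphi^*)=\rho(\varphi)$.
\end{lem}

\begin{proof}
Suppose that $\varphi$ is not integral. Then for some $s\geq1$ the matrix $\ell^s\varphi$ is integral and has nonzero reduction. It maps $\Lambda$ into $\ell(L\oplus L)$, so its reduction kills the graph of $a$ modulo $\ell$. This is impossible, as $1$ and $a$ are linearly independent modulo $\ell$. Thus $\varphi$ is integral. Its reduction preserves the graph of $a$, which means
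$$
\varphi_{21}+\varphi_{22}\,a\equiv a(\varphi_{11}+\varphi_{12}\,a)=\varphi_{11}\,a \pmod \ell .
$$
The congruences follow.
\end{proof}

We next define $\varepsilon$. A nontrivial character of the Galois group of $T\to C\times J$ gives an exterior product of local systems of rank one, whose factor on $J$ is nontrivial. Such a local system has no cohomology. Hence $H^1(T,\Q_\ell)=H^1(C\times J,\Q_\ell)$. It follows that $\Alb(T)\to J\times J$ is an isogeny, and that it identifies $H_1(T,\Z_\ell)/{\rm torsion}$ with the image of $\pi_1(T)$ in $L\oplus L$, which is $\Lambda$.

For a line bundle $N$ on $T\times T$, let $\beta_N$ be the K\"unneth component of $c_1(N)$ in $H^1(T,\Z_\ell)\otimes H^1(T,\Z_\ell)$. It is a $\Z_\ell$-valued bilinear form on $\Lambda$, and comes from the homomorphism defined by $N$ from $\Alb(T)$ to its dual. Since $\End(J)=\Z$, it is a rational combination of $e(u,u')$, $e(u,v')$, $e(v,u')$ and $e(v,v')$. Therefore
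$$
\beta_N(\xi,\xi')=\eta(\varphi_N\xi,\xi')
$$
for a unique $\varphi_N\in M_2(\Q_\ell)$. As $\eta$ is unimodular, $\varphi_N$ lies in $R$. We put
$$
\varepsilon(N)=\rho(\varphi_N).
$$
This is additive in $N$, and vanishes on numerically trivial bundles. Classes of degree $1$ anticommute, so
\begin{equation}\label{swap}
\beta_{\sigma^*N}(\xi,\xi')=-\beta_N(\xi',\xi).
\end{equation}
Thus $\varphi_{\sigma^*N}=-\varphi_N^*$, and $\varepsilon\circ\sigma^*=-\varepsilon$ by Lemma \ref{order}. So Proposition \ref{parity} applies to $T$ and $\varepsilon$. For $x\in K_0(T\times J,\alpha)$ and $y\in K_0(T\times J,\alpha^{-1})$, we write $\varphi(x,y)=\varphi_{\det(x*y)}$.

\begin{lem}\label{unit}
There are classes $x_0$ and $y_0$ such that $\varphi(x_0,y_0)$ is a unit of $R$.
\end{lem}

\begin{proof}
Consider
$$
s:T\times C\to J,\qquad s(t,P)=j(p(t))+j(P).
$$
The class $s^*(\chi_1\cup\chi_2)$ is the sum of two classes pulled back from $H^2(C,\mu_\ell)$, which are Chern classes, and of a class in $H^1(T,\Z/\ell)\otimes H^1(C,\Z/\ell)$. By \eqref{cup}, the latter is the pairing
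$$
\Lambda\times L\to\Z/\ell,\qquad((u,v),u')\mapsto e(au,u')=e(v,u').
$$
Up to sign, the $\Z_\ell$-valued pairing $e(v,u')$ is the Chern class of the pullback under $q\times{\rm id}$ of the Poincar\'e bundle on $J\times C$. So there is a line bundle $Q$ on $T\times C$ whose class in $H^2(T\times C,\mu_\ell)$ is $s^*(\chi_1\cup\chi_2)$, and such that the component of $c_1(Q)$ in $H^1(T,\Z_\ell)\otimes H^1(C,\Z_\ell)$ is $e(v,u')$. The pullback of our gerbe under $s$ is then the gerbe of $\ell$-th roots of $Q$. It carries a twisted line bundle $\sM$ with $\sM^{\otimes\ell}=Q$. Let $\iota=({\rm pr}_T,s):T\times C\to T\times J$, which is a closed immersion, and set
$$
x_0=[\iota_*\sM],\qquad y_0=[\iota_*\sM^{-1}].
$$

Let $(t,t')\in T\times T$, and put $P=p(t)$ and $P'=p(t')$. Over $(t,t')$, the sheaves $p_{13}^*\iota_*\sM$ and $p_{23}^*\iota_*\sM^{-1}$ are supported on the curves $j(P)+j(C)$ and $j(P')+j(C)$, whose intersection number is $2$. If $P'\notin\{P,\bar P\}$, these curves are distinct, and both pass through the two distinct points
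$$
j(P)+j(P'),\qquad j(P)+j(\bar P)=j(P')+j(\bar P').
$$
So they meet transversally at these points and nowhere else. On the open set where $P'\notin\{P,\bar P\}$, the class $x_0*y_0$ is therefore represented by $N_1\oplus N_2$, where $N_1$ and $N_2$ are the line bundles on $T\times T$ with fibres
$$
\sM_{(t,P')}\otimes\sM_{(t',P)}^{-1},\qquad
\sM_{(t,\bar P)}\otimes\sM_{(t',\bar P')}^{-1}.
$$
They are untwisted, because in each product the two factors lie over the same point of $J$. The map $p\times p$ is smooth with connected fibres, so every divisor supported outside this open set comes from $C\times C$. Thus
$$
\det(x_0*y_0)\cong N_1\otimes N_2\otimes N_3,
$$
with $N_3$ pulled back from $C\times C$.

Put $Q_1=({\rm id}\times p)^*Q$, so that $\beta_{Q_1}=e(v,u')$. One has $N_1^{\otimes\ell}=Q_1\otimes\sigma^*Q_1^{-1}$, and \eqref{swap} gives
$$
\ell\,\beta_{N_1}=e(v,u')-e(u,v'),
$$
that is, $\varphi_{N_1}=1$. The bundle $N_2^{\otimes\ell}$ is an exterior product, so $\varphi_{N_2}=0$. Finally $\beta_{N_3}$ is an integral multiple of $e(u,u')=\eta(\nu\xi,\xi')$, where $\nu(u,v)=(0,\ell u)$. Hence $\varphi(x_0,y_0)\in1+\Z\nu$. As $\nu\in R$ and $\nu^2=0$, this is a unit.
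\end{proof}

We can now compute the rank. Let $x$ and $y$ be arbitrary. By \eqref{untwist} and the Grothendieck--Riemann--Roch theorem,
$$
{\rm ch}(x*y)=p_{12*}\big(p_{13}^*{\rm ch}(x')\cdot p_{23}^*{\rm ch}(y')\big)
$$
in $\Q_\ell$-cohomology, the Todd class of $J$ being $1$. The component of this class in $H^1(T)\otimes H^1(T)$ involves only the components of ${\rm ch}(x')$ and ${\rm ch}(y')$ in $H^1(T)\otimes H^{\rm odd}(J)$. So $\varphi(x,y)$ is a composite of linear maps
$$
\Lambda\otimes\Q_\ell\xrightarrow{\ f_x\ }H^{\rm odd}(J,\Q_\ell)\xrightarrow{\ F_y\ }\Lambda\otimes\Q_\ell,
$$
where $f_x$ depends only on $x$, and $F_y$ only on $y$. All three spaces have dimension $8$. By Lemma \ref{unit}, the maps $f_{x_0}$ and $F_{y_0}$ are isomorphisms. Consequently
$$
\varphi(x,y)=\varphi(x_0,y)\,\varphi(x_0,y_0)^{-1}\,\varphi(x,y_0).
$$
The three factors lie in $R$, and $\rho$ is a ring homomorphism. So the pairing $\rho(\varphi(x,y))$ is the product of a linear form in $x$ and a linear form in $y$. It does not vanish at $(x_0,y_0)$. Therefore
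$$
r(U(J,\alpha))=1.
$$

By Proposition \ref{parity}, the rank $r$ modulo $2$ is a homomorphism on the Grothendieck group of noncommutative Chow motives, and kills the motives of all varieties. This proves the assertions of Theorem \ref{B} on $\Perf(J,\alpha)$.

For the last assertion, choose such a class $\alpha_\ell$ for each odd prime $\ell$ invertible in $k$, and let $r_\ell$ be the corresponding rank. By Proposition \ref{parity}, on a given twisted variety $r_\ell$ is even for all but finitely many $\ell$. Hence the $r_\ell$ define a homomorphism $\Gamma^{\tw}/\Gamma\to\bigoplus_\ell\Z/2$. The cyclic algebra representing $\alpha_\ell$ has rank $\ell^2$, so $[\Perf(J,\alpha_\ell)]$ maps to the basis vector with index $\ell$. The homomorphism is thus surjective. \qed

\end{document}
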